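# The approximation ratio of RePair is 2^{(log n)^{1/2+o(1)}}

Claude

*Autonomous unpublished manuscript*

**Abstract.** The approximation ratio of RePair for the smallest grammar problem was known only to lie between Ω(log n / log log n) and O((n/log n)^{2/3}). We show that it lies between 2^{Ω(√(log n))} and 2^{O(√(log n · log log n))}. Thus RePair is an n^{o(1)}-approximation, but not a polylogarithmic one. Both bounds hold for every tie-breaking rule, and the lower bound holds on binary words.

## 1. Introduction

The size of a grammar is the total length of its right-hand sides. Let g(w) be the size of a smallest grammar generating exactly the word w. Logarithms are binary.

A *digram* is a word of length two. Its *frequency* in a word is its maximum number of pairwise disjoint occurrences. RePair [9], the merging procedure also known as byte-pair encoding, starts from w₀ = w. Step t picks a digram of maximum frequency m_t ≥ 2 in w_{t−1} and replaces its occurrences, from left to right, by a fresh symbol. This gives w_t. The algorithm stops when no digram has frequency at least 2. Its output has size twice the number of steps plus the length of the final string. An *execution* is any complete sequence of such steps, with ties broken arbitrarily.

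**Previous results.** Charikar et al. [3] proved in 2005 that the approximation ratio of RePair is O((n/log n)^{2/3}) and Ω(√(log n)). They singled out the analysis of RePair and the other "global" algorithms as an open problem. Hucke, Jeż and Lohrey [7] (see also [2]) raised the lower bound to Ω(log n / log log n). To my knowledge neither bound has been improved since. Hucke [6] recently proved Ω(log n / log log n) for the related algorithm Greedy. The constant-factor guarantees for byte-pair encoding in [8] concern a different objective, the length saved by a given number of merges.

**New results.**

**Theorem 1.** For every sufficiently large n there is a binary word w of length at most n on which every execution of RePair outputs a grammar of size at least g(w) · 2^{Ω(√(log n))}.

**Theorem 2.** On every word w of length n ≥ 4, over any alphabet, every execution of RePair outputs a grammar of size at most g(w) · 2^{O(√(log n · log log n))}.

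A factor √(log log n) in the exponent remains open. Section 5 shows that both theorems also hold for the variant of RePair defined in [3]. Since one edit changes g by at most a constant factor, Theorem 2 also lowers the O((n/log n)^{2/3}) bound on the multiplicative sensitivity of RePair [1] to n^{o(1)}.

**Method.** The starting point is the *grammar boosting* of De and Kempa [4]. They list repeated expansions of chosen nonterminals, separated by sentinels, and so force every execution to build a prescribed good grammar. Their aim was to avoid the unknown approximation ratio.

We use the same device to force a bad grammar, namely the dyadic parse of many shifted copies of a word. Shifts also make Bisection fail [3]. As in [6], we tolerate arbitrary steps inside auxiliary words that have served their purpose.

The forcing is expensive, because carrying a shift across a long stretch uses up a large factor in frequency. The proof of Theorem 2 shows that this cost is unavoidable on every input.

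## 2. Preliminaries

*Time t* is the moment after step t. A word u over the symbols existing at some time can be *evolved* in isolation, by applying the later replacements of the execution to it. Write f_t(u) for the result at time t. Its symbols are *tokens*, and each covers an interval of u.

The *gaps* of u are its two ends and the positions between its letters. A gap *survives* until a replacement straddles it. The *trace* of an interval at time t is the word formed by the tokens that start in it.

Let ρ(u) be the number of maximal runs of equal symbols in u, and put L = ⌈log n⌉ + 2. We use five elementary facts.

**(F1)** The sequence m_t is nonincreasing. Old digrams gain no occurrences, and the symbol created in step t occurs only m_t times.

**(F2)** Suppose a gap of an evolving word has digram d around it at time t, and d′ at time t′ ≥ t. Then the frequency of d′ in w_{t′} is at most that of d in w_t. Indeed, disjoint occurrences of d′ expand to disjoint occurrences of d.

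**(F3)** If the gap u|v survives in uv until time t, then f_t(uv) = f_t(u)f_t(v).

**(F4)** Let y be nonempty. If x|y survives in xy and y|z survives in yz until time t, then both survive in xyz until time t.

Facts (F3) and (F4) follow by induction on the steps. Whether a scan straddles a gap depends only on the word to its left and the first symbol to its right. At an unstraddled gap the scan restarts.

**(F5)** If an interval is at some time covered exactly by a word with r runs, then all its later traces have at most rL runs.

It suffices to treat r = 1. By (F3), the trace is f_t(c^i) for some symbol c and some i ≤ n, followed by at most one token. For i ≥ 1, the word f_t(c^i) always has the form Z^j y with j ≥ 1 and log j + |y| ≤ log i. To see this, note that a step ZZ with j ≥ 2 at least halves j and lengthens y by at most one. In every other case neither j nor |y| needs to increase.

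## 3. The lower bound

### 3.1 Construction

Let k be large and T = 2^k. For y = (y₀, y₁) ∈ {1,…,T}², define a word W_y of length T² + T. Its letter in column i is the pair (i, y_{(i/T) mod 2}) if T divides i, and is i otherwise.

- The *rows* are the T³ words W_y[e+1 .. e+T²], where 0 ≤ e < T.
- The *windows* are the distinct factors of the words W_y that have length 2^j for some 1 ≤ j ≤ k.

A window contains at most one column divisible by T. Hence there are at most N = 2T³ windows of each length. Sort the windows by length and then by first column, breaking ties arbitrarily. Give the i-th window u of length 2^j the weight

c(u) = (N + 1 − i) β_j, where β_j = N^{3(k−j+1)}.

Summing a geometric series gives

β_j > T³ + (total weight of all windows longer than 2^j).  (1)

In particular, the weights strictly decrease along the list.

The *control* of u is the word (u #_u)^{c(u)−1} u, where #_u is a fresh letter. Let x_k be the concatenation of all rows and all controls, with distinct fresh separators between them. It has length 2^{O(k²)} and O(kT³) distinct letters.

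**Lemma 3.** g(x_k) = O(k³T³).

*Proof.* Each of the O(kT³) windows is the concatenation of two shorter windows or two letters. Its control costs O(k²) more, by repeated squaring.

Columns T+1,…,T² of W_y consist of T − 1 windows, which costs O(T³) over all y. Each row consists of such a middle part and O(k) further windows or letters. ∎

**Lemma 4.** Every execution on x_k ends with a string of length at least T⁴.

*Proof.* Call a factor of a row or window *aligned* if its length is some 2^j ≤ T and its offset from the start of that row or window is divisible by 2^j. We maintain an initial segment of the list of windows, called *done*, with the following invariant.

- Each done window has one symbol.
- In each row, and in each copy of an undone window in its control, the tokens are the maximal aligned factors that are letters or done windows.
- The separators, and the letters #_v for undone v, are unmerged.
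- In the control of a done window v, every digram covers a letter #_v.

Initially nothing is done. Let u be the first undone window, of length 2^j, and let u′, u″ be the symbols of its halves. The digram u′u″ has frequency at least c(u) ≥ 2.

Every other digram occurring outside the done controls has smaller frequency:

- A digram containing a separator has frequency 1.
- A digram containing #_v, with v undone, has frequency at most c(v) − 1.
- Any other digram occurs at most once in each row or window copy, because columns increase. By (1), it has fewer than β_j occurrences in rows and copies of longer windows. Among undone windows of length 2^j it occurs in at most one, say v ≠ u. This contributes c(v) ≤ c(u) − β_j.

So RePair picks either u′u″ or a digram of a done control. The second choice affects only that control and preserves the invariant. Eventually RePair picks u′u″.

Consider an occurrence of u′u″. It lies in a row or window whose length is a multiple of 2^j. Suppose u′ were the right half of an aligned factor of length 2^j. That factor would be a window with a smaller first column than u, and hence done. This contradicts the maximality of the token u′.

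The occurrences of u′u″ are therefore exactly the aligned factors equal to u. After the step, the invariant holds with u done.

When all windows are done, each row consists of T tokens of length T. Two consecutive tokens cover two consecutive multiples of T, so they determine y. Their first column determines e and their position in the row. Every digram in a row thus occurs only once, and the T⁴ row tokens never change again. ∎

### 3.2 Reduction to two letters

Let μ(x) be the minimum length of the final string over all executions on x.

**Observation.** Suppose an execution reaches a string xy, up to renaming of symbols. Suppose also that the digram at the gap x|y occurs once, and that every digram of y contains a symbol absent from x. Then the final string has length at least μ(x).

Indeed, the gap survives by (F2), and the two sides never share a digram. The steps that affect the left side therefore form a complete execution on x.

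**Shrinking the alphabet.** Let x have σ distinct letters and put q = ⌈√σ⌉. Identify the letters with pairs (a,b), where a and b range over two disjoint alphabets of size q. Add copies a′, a″, b′, b″ of these new letters, and one more letter §.

Put c = |x| + q² + 1. Form x̃ by writing each letter (a,b) of x as ab, appending §, and then appending

(b′ a b a′ b″ a b a″)^c

for each of the q² pairs (a,b).

Each digram ab has frequency at least 2c until it is replaced. Every other digram of x̃ has frequency at most c + q² < 2c. By (F2), the first q² steps replace exactly the digrams ab. The Observation gives μ(x̃) ≥ μ(x). Moreover,

|x̃| = O(q⁴|x|) and g(x̃) ≤ g(x) + O(q² log |x̃|).

The word x̃ has 6q + 1 letters. It alternates between the class of letters a, a′, a″, § and the class of letters b, b′, b″, and it ends in the first class.

Starting from x_k, iterate this construction until at most 49 letters remain. This takes O(log k) iterations, and the alphabet sizes sum to O(kT³). The resulting word x has length 2^{O(k²)} and satisfies g(x) = O(k³T³) and μ(x) ≥ T⁴.

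**The last step.** Let r = 49 and c = |x| + 2. Number the letters of each class from 0. Encode letter i of the first class by 0^{2^i}, and letter i of the second class by 1^{2^i}. Append 1^{c·2^r} 0^{c·2^r}, and call the result w.

Write A₀ = 0, B₀ = 1, A_{i+1} → A_iA_i and B_{i+1} → B_iB_i. If A_i is the latest of the A-symbols and i < r, then A_iA_i has frequency at least c. The same holds for the B-symbols.

Fewer than c gaps of w lie between different bits, and A_rA_r and B_rB_r have frequency at most c/2. So the first 2r steps create A₁,…,A_r and B₁,…,B_r. They yield x B_r^c A_r^c, up to renaming.

By the Observation, μ(w) ≥ T⁴. Also |w| = 2^{O(k²)} and g(w) = O(k³T³). Every execution on w therefore has ratio Ω(2^k/k³). Taking k to be a sufficiently small constant multiple of √(log n) proves Theorem 1. ∎

## 4. The upper bound

Fix an execution and an integer h with 1 ≤ h ≤ L. Put s = 2^h.

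- A *round* consists of the steps with M ≤ m_t < 2M, where M is a power of 2.
- A *phase* consists of the steps with τ ≤ m_t < sτ, where τ is a power of s.

We ignore empty rounds and phases. There are at most 1 + (log n)/h phases, each with at most h rounds.

Fix a phase. A digram is *dead* at time t if its frequency in w_t is below τ. An inner gap of an evolving word is dead if the digram around it is dead. By (F2), a dead gap stays dead and survives the phase.

The idea of the proof is as follows. A disagreement between two parses of the same word cannot travel far without leaving dead gaps in one of them (Lemma 6). Dead gaps block later disagreements, so each word has few essentially different parses during a phase (Lemma 8). Consequently, a suitable description of the current string grows by only a polylogarithmic factor per phase (Lemma 10).

### 4.1 One round

Fix a round. A symbol is *old* if it exists at the start of the round, and *new* if the round creates it.

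A new symbol has fewer than 2M occurrences, and each use of it in a rule of the round consumes at least M of them. So it appears at most once in the right-hand sides of the round's rules. These rules therefore form a forest.

Call the expansions of the roots of this forest into old symbols the *root words*. By (F3), a root word evolves into a single token during the round.

**Lemma 5.**

(a) No digram has two disjoint occurrences in the collection of root words.

(b) Let u be a word of old symbols, with |u| ≥ 2, that is not a factor of a root word. Then u has a set of at most three consecutive inner gaps with two properties. In every occurrence of u, one of these gaps survives the round. The prefix of u before each of them is a letter or a factor of a root word. The mirror statement holds for suffixes.

*Proof.* (a) Each root symbol has at least M occurrences at the end of the round. Two disjoint occurrences would give the digram frequency at least 2M at the start, which is impossible.

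(b) By (a), no word of length three occurs twice in the root words. Take the least j ≥ 2 such that u[1..j] is not a factor of a root word. Let v be the suffix of u[1..j] of length min(j,4).

Then v is not a factor of a root word either. This is clear for j ≤ 4. For j > 4, an occurrence of v would share its first three letters with the occurrence of u[1..j−1], and so would extend that occurrence to u[1..j].

Hence v never lies inside one token during the round. Take the inner gaps of v. ∎

**Lemma 6.** Let I = [p,q] and I′ = [p′,q′] be intervals of a word of old symbols, and suppose J = I ∩ I′ has positive length. Evolve I and I′ separately through the round. Then J splits into possibly empty intervals J_L, J_M, J_R with the following properties.

(a) Either both ends of J_M survive the round in both evolutions, or J_M is at some time covered exactly, in both, by a word with at most one run.

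(b) J_L is empty if p = p′. It splits into *blocks*. Each block is a power of an old symbol, or is at some time a single token in both evolutions.

(c) Call the gaps between consecutive blocks *cuts*. All but fewer than s cuts of J_L are *good*. A good cut survives the round and is dead in one of the two evolutions. If that evolution is the one of I, the same holds in the evolution of [p,q′].

The mirror statements of (b) and (c) hold for J_R.

*Proof.* Call a gap *common* if it has survived so far in both evolutions. Let t* be the last time, from the start to the end of the round, at which a common gap exists.

For t ≤ t*, let ℓ_t and r_t be the leftmost and rightmost common gaps. By (F3), both evolutions have the same tokens between these gaps. Call these tokens the *core*. Put J_M = [ℓ_{t*}, r_{t*}], and let J_L and J_R be the parts of J on either side.

Suppose the core contains adjacent tokens c ≠ d. Then the next step leaves a common gap. If the step replaces cd, this is the gap before c. Otherwise it is the gap between c and d. This proves (a).

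*Blocks.* If p = p′, then ℓ never moves. In general, a step t ≤ t* that moves ℓ replaces a digram XC, where C is the first core token.

- If X ≠ C, then ℓ moves over exactly that token.
- If X = C, then C is old, and ℓ does not move beyond the initial run of C's in the core.

The tokens over which ℓ moves therefore tile J_L. Tiles passed in the same step are equal.

Let b be a gap that ℓ reaches in step t and leaves in step t′ ≤ t*. Let B be the tile ending at b, a token at time t − 1. Let C be the tile starting at b, a token at time t′ − 1. Declare b a cut if B ≠ C.

If B = C, this symbol is old, because it occurs twice in the derivation tree of the symbol created in step t′. This proves (b).

*Cuts.* Let b be a cut, and let step t′ replace XC. Then X ≠ C, since otherwise X would be old, giving B = X = C.

The step removes b in only one evolution. Otherwise the left end of X would be a common gap to the left of b. Without loss of generality, b survives the step in I. Let X′C be the digram around b in I after the step. We claim that

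the frequency of X′C in w_{t′} is at most m_t − m_{t′}.  (2)

First suppose C was created in step t or later. By (F1) it had at most m_t occurrences, and step t′ consumes m_{t′} of them. This gives (2).

Otherwise C exists at time t − 1. Since B ≠ C, the occurrences of BC in w_{t−1} are disjoint, so there are at most m_t of them. Expanded back to time t − 1, both X and X′ end in B. Step t′ thus removes the middle gaps of m_{t′} occurrences of BC. Each occurrence of X′C in w_{t′} sits at a different one of the remaining middle gaps. This again gives (2).

Call b good if m_t − m_{t′} < τ. By (2), a good cut is dead. The time intervals [t,t′] of different cuts overlap at most in endpoints. The differences m_t − m_{t′} therefore sum to less than sτ, so fewer than s cuts are not good.

Finally, apply (F3) and (F4) at time t′ − 1 to the intervals [p,b], [b,r_{t′−1}] and [r_{t′−1},q′]. They show that [p,q′] and I have the same tokens on [p,r_{t′−1}] up to that time. So b also survives step t′ in [p,q′], and the proof of (2) applies there unchanged.

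The argument depends on the scanning direction only through (F3) and (F4), whose statements are symmetric. It therefore applies to J_R as well. ∎

### 4.2 Factors of root words

A *checkpoint* is the start of the phase or the end of one of its rounds. A *root phrase* at checkpoint t is a word f_t(v), where v is a factor of a root word H from a round of this phase that has ended by time t.

**Lemma 7.** Let t and H be as above.

(a) If a digram cc occurs in a root phrase of H, then cc occurs in the string at the start of H's round.

(b) With O(sL) exceptions, each distinct digram of a root phrase of H is dead at time t, or has the form cc or Cc. Here cc occurs at the start of H's round, and C is the symbol with rule C → cc.

(c) There is a collection of words of total length at most 2|H|, depending only on H and t, with the following property. Every root phrase of H is a concatenation of O(L) factors of these words and one word with O(sL) runs.

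*Proof.* (a) The digram cc expands to a square in H. By Lemma 5(a), c is an old symbol of H's round. So cc is a factor of H.

(b) Apply Lemma 6 with I = [p,q] the interval of v and I′ = [0,|H|]. Only the two ends of H survive in I′. Hence every good cut is dead in I. Also, the trace of J_M has at most L runs: in the first case of Lemma 6(a), J_M is empty or is all of H, and in the second case (F5) applies.

A block between two good cuts evolves in isolation. It is a single token, or it is c^j with j ≤ 3, by Lemma 5(a). Its only possible digrams are cc and Cc. There are O(s) other blocks, and each has a trace with at most L runs. This proves (b).

(c) Let b be the last good cut of J_L, or p if there is none. Let b′ be the first good cut of J_R, or q if there is none. The part of the phrase between b and b′ has at most (2s+1)L runs. By Lemma 6(c), the part before b is a prefix of f_t([p,|H|]).

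For every gap i < |H|, draw an edge from i to the right end of the first token of f_t([i,|H|]). Label the edge with that token. This gives a tree with |H| edges, rooted at the gap |H|. By (F3), the path from p to the root spells f_t([p,|H|]).

Heavy-path decomposition [11] partitions the edges into paths so that each path to the root meets O(log |H|) of them. Put the labels of these paths into the collection. Treat the part after b′ symmetrically, using the prefixes of H. ∎

### 4.3 Few parses in a phase

Put K = (s+2)L and fix a checkpoint t. An interval of the string at the start of the phase is *cheap* if one of the following holds.

- At some time up to t, it is covered exactly by a word with at most 4K runs.
- At the start of a round that ends by time t, it is covered exactly by a factor of a root word of that round.

By (F5) and (F3), the trace of a cheap interval at time t either has at most 4KL runs, or is a root phrase followed by at most one token.

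**Lemma 8.** Let V be a factor of the string at the start of the phase. There is a set of O(h²) intervals of V with the following property. Every occurrence of V splits into O(h) cheap intervals and at most one interval from the set. The ends of the latter survive until time t in that occurrence.

*Proof.* We proceed round by round. Each occurrence is either finished or has a *state*. A state is an interval of V, together with a marking of some of its ends as *sealed*. We maintain three conditions for each occurrence:

- Both ends of its interval have survived so far.
- Sealed ends survive the whole phase.
- The rest of the occurrence has been split into cheap intervals.

Initially all occurrences have the interval V, with no sealed end.

Consider one round and one state. By (F3), its interval carries the same word u in all its occurrences. If both ends are sealed, keep the state. Otherwise, if u is a letter or a factor of a root word, declare the interval cheap and finish these occurrences.

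In the remaining case, move each unsealed end inward to a gap from Lemma 5(b) that survives the round in the given occurrence. The parts cut off are cheap. If the ends meet or cross, then u splits into two cheap intervals and the occurrence is finished.

Otherwise the occurrence receives one of at most nine intervals, which we call *variants*. Corresponding ends of two variants differ by at most two letters of u. Classify each variant by its word at the end of the round.

1. If the word has at most 4K runs, declare the variant cheap and finish its occurrences.
2. Otherwise, if a dead gap is separated from an unsealed end by at most K runs, move that end to the gap and seal it.
3. All remaining variants receive one common state, with the same seals as before.

To justify case 3, fix one such variant I and let I′ be any other. They overlap, since both have more than 4K letters. Apply Lemma 6.

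Suppose J_L has a good cut. Then J_L is nonempty, so the left end is unsealed. The first good cut is preceded by at most two letters and s blocks. By (F5), it is preceded by at most K runs in the evolution where it is dead. That variant would fall under case 2, a contradiction.

So J_L has at most s blocks. In both evolutions, the trace of everything to the left of J_M has at most K runs. The same holds on the right.

The trace of J_M therefore has more than 2K ≥ L runs. By Lemma 6(a) and (F5), both ends of J_M survive in both evolutions. Thus I and I′ have the same tokens on J_M.

Delete K runs from each unsealed end of the evolved word of I. The remaining interval does not depend on I′ and lies in J_M. Its ends therefore survive in every such I′, and at most 2K runs of I′ remain on either side. This interval is the common state.

Each round adds O(1) cheap intervals to each occurrence. There is always at most one state with no seal. It creates at most nine states with one seal per round, so there are at most 9h such states at any time. Each of these creates at most three states with two seals per round. The total number of states is O(h²). ∎

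### 4.4 Descriptions

A *(κ,Λ)-description* of a word is a grammar for it with at most κ nonterminals and two kinds of rules. A rule is either X → YZ, or X → α for a nonempty word α over the alphabet of the described word. The words α are called *atoms*, and they must have at most Λ runs in total.

A word with such a description has at most κ + 2Λ distinct digrams.

We use Rytter's theorem [10]: if a word of length N ≥ 2 splits into z phrases, each a letter or a factor of the preceding prefix, then it has a Chomsky-normal-form grammar of size O(z log N).

**Lemma 9.** Let x and D be words, with |x| ≤ n. Suppose x splits into z phrases, each a factor of D or of the preceding prefix of x. Then x has an (O(zL), ρ(D) + 2z)-description.

*Proof.* Fix a source for each phrase. Following sources maps each position of x to a position of D.

For each phrase, cut D before the image of its first position and after the image of its last position. This produces at most 2z + 1 atoms, with at most ρ(D) + 2z runs in total. By induction from left to right, the image of each phrase is a sequence of whole atoms.

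Regard the atoms as letters. Then Dx has length O(n) and splits into at most 3z + 1 phrases as in Rytter's theorem. Apply the theorem and extract the suffix x. The extraction needs at most one new rule for each node on a root-to-leaf path. ∎

**Lemma 10.** Suppose the string at the start of a phase has a (κ,Λ)-description, and put Φ = Λ + sκ. Then the phase has at most L^{O(1)}Φ steps. The string at its end has a (κ′,Λ′)-description with Λ′ + sκ′ ≤ L^{O(1)}Φ. The implied constants are absolute.

*Proof.* **A factorization.** Fix a checkpoint t, and apply Lemma 8 to the expansion of each nonterminal. Each node of the derivation tree is an occurrence of such an expansion. It thus has O(h) cheap intervals and at most one distinguished interval.

Traverse the tree depth first, from left to right. At each node do the following.

- If the node has no distinguished interval, output the traces of its cheap intervals.
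- If an earlier visited node had the same nonterminal and the same distinguished interval, output the traces of all the node's intervals. The earlier node lies entirely to the left. By (F3), the trace of the distinguished interval is a factor of the preceding prefix of w_t. Call it a *copy*.
- Otherwise *expand* the node. That is, visit its two children, or output the trace of its atom.

Each nonterminal is expanded O(h²) times, so O(κh²) nodes are visited. Hence w_t splits into O(κh³) phrases. Each is a copy, a root phrase, or some other word, which we call a *literal*. By (F5), the total number of runs in the literals is

O(h²LΛ + κh³KL) ≤ L^{O(1)}Φ.

**The number of steps.** Let E be the set of digrams that occur, at some checkpoint, in one of three ways: inside a literal, across a phrase border, or as an exception in Lemma 7(b). There are at most h + 1 checkpoints, so |E| ≤ L^{O(1)}Φ.

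The leftmost occurrence of a digram is never inside a copy. It follows that every digram cc occurring at a checkpoint belongs to E. Indeed, take its leftmost occurrence at the earliest such checkpoint. By Lemma 7(a), that occurrence is not inside a root phrase either.

By Lemma 7(b), every non-dead digram at a checkpoint therefore belongs to E, or is the digram Cc for some cc ∈ E. There are at most 2|E| such digrams.

A round has Σ_H (|H| − 1) steps, where H ranges over its root words. Each digram of a root word has frequency at least M ≥ τ at the start of the round, so it is not dead then. By Lemma 5(a), it occurs at most twice in the root words.

So the round has at most 4|E| steps, and the phase has R ≤ 4h|E| ≤ L^{O(1)}Φ steps.

**The new description.** Take the factorization at the end of the phase, and split each root phrase by Lemma 7(c). This gives z = O(κh³L) phrases. Let D be the concatenation of:

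- all literals;
- the word with O(sL) runs from each root phrase;
- the collections of Lemma 7(c), over all root words of the phase.

The collections have total length at most Σ_H 2|H| ≤ 4R. Hence ρ(D) ≤ L^{O(1)}Φ.

Lemma 9 now gives κ′ = O(κh³L²) and Λ′ ≤ ρ(D) + 2z. Since h ≤ L, the claim follows. ∎

**Proof of Theorem 2.** A smallest grammar for w, put into Chomsky normal form, is a description with Φ = O(s·g(w)). Apply Lemma 10 to each of the at most 1 + (log n)/h phases. The total number of steps and the final value of Φ are both at most

g(w) · 2^h · L^{O(1 + (log n)/h)}.

Each digram occurs at most twice in the final string. Its length is therefore at most 2(κ + 2Λ) + 1 = O(Φ), where κ, Λ and Φ refer to the final description. Choose h = ⌈√(log n · log log n)⌉. ∎

## 5. The maximal-string variant

In the variant of [3], frequencies are counted over all right-hand sides. A step replaces a longest word γ among the words of length at least two that have maximum frequency m ≥ 2.

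We show that each execution of this variant refines to an execution in our sense. Furuya et al. [5] proved a related statement about maximal repeats.

Assume inductively that every digram of a non-start rule has frequency 1 in the whole grammar. Then γ occurs only in the start rule. Each digram of γ has frequency exactly m, and has no two disjoint occurrences within γ. There are three cases.

- **γ contains a digram ab with a ≠ b.** All occurrences of ab lie in the m chosen occurrences of γ. Replace ab, and then absorb the remaining letters of γ one at a time.
- **γ = cc.** This is already a digram step.
- **γ = ccc.** Since cc and ccc have equal frequency, every maximal run of c of length at least two has length three. Replace cc by C, and then replace Cc.

Each of these digram steps has frequency m, which is the maximum by (F1). Afterwards no digram of γ remains in the start rule, since it would have had m + 1 disjoint occurrences. The inductive assumption is thus preserved, and both procedures stop at the same string.

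A rule of size |γ| has become rules of total size 2(|γ| − 1). The two outputs differ in size by a factor of at most two, so Theorems 1 and 2 hold for this variant as well.
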